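\documentclass[10pt,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[theo]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\def\P{{\mathbb P}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\Xan{{X^{\mathrm{an}}}}
\def\Kb{{\overline K}}
\def\kcirc{{K^\circ}}
\def\SP{{\mathscr P}}
\def\MA{{\mathrm{MA}}}
\def\PSH{{\mathrm{PSH}}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\vol}{vol}
\newcommand{\metr}{{\|\hspace{1ex}\|}}

\title[Monge--Amp\`ere for $p$-adic volume forms]{On the non-Archimedean Monge--Amp\`ere equation for $p$-adic volume forms}
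\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety over a non-Archimedean local field $K$.
We develop a regularity theory for the Monge--Amp\`ere operator of the Berkovich space of $X$ along the compact manifold $X(K)$.
We show that the equilibrium measure of $X(K)$ is a volume form with a positive Lipschitz density, and that this regularity is optimal.
Conversely, we solve the Monge--Amp\`ere equation for volume forms on $X(K)$.
For positive Lipschitz densities, we prove that positive solutions have H\"older exponent larger than one on $X(K)$, and that positivity is stable under weak perturbations of the volume form.
We do not use resolution of singularities.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $n$ over a non-Archimedean field $K$ and let $L$ be an ample line bundle on $X$.
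Given a positive Radon measure $\mu$ of mass $\deg_L(X)$ on the Berkovich space $\Xan$, one looks for a continuous semipositive metric of $L$ whose Chambert-Loir measure \cite{CL} satisfies
\begin{equation}\label{MA equation}
c_1(L,\metr)^{\wedge n}=\mu .
\end{equation}
Over the complex numbers, Yau's theorem \cite{Yau} gives existence together with regularity: a smooth volume form has a smooth positive potential.

The non-Archimedean theory has mostly been concerned with existence.
Boucksom, Favre and Jonsson found continuous solutions for measures on a skeleton in residue characteristic zero \cite{BFJ,BGJKM}.
Assuming resolution of singularities, this was extended to equicharacteristic $p$ in \cite{GJKM} and to mixed characteristic by Fang, Gubler and K\"unnemann \cite{FGK}.
The underlying continuity of envelopes has recently been proved for unibranch varieties over discretely valued fields of equicharacteristic zero and over trivially valued fields \cite{Wu,FHX}.
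Uniqueness is due to Yuan and Zhang \cite{YZ}.
Regularity beyond continuity has been obtained on faces of skeleta, in situations where \eqref{MA equation} reduces to a real Monge--Amp\`ere equation \cite{Vil}.

If $K$ is a local field, then $\Xan$ contains the compact $K$-analytic manifold $X(K)$.
It carries smooth volume forms in the literal sense, such as the measure $|\Omega|$ of a nowhere vanishing $n$-form.
These measures give no mass to any skeleton.
For curves, potential theory relative to $X(K)$ is classical \cite{Rum}, and the equilibrium measure of $\P^1(K)$ is the invariant measure \cite{FP}.
Over the real numbers, the equilibrium measure is known to be absolutely continuous for symmetric convex bodies by Bedford and Taylor \cite{BT} and for compact algebraic manifolds by Berman and Ortega-Cerd\`a \cite{BOC}.

In this paper, we study both directions of \eqref{MA equation} on $X(K)$ in arbitrary dimension.
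Let $K$ be a non-Archimedean local field of any characteristic.
Its residue field has $q$ elements and we normalize the absolute value by $|\pi|=q^{-1}$ for a uniformizer $\pi$.
Passing to a power of $L$, we assume that $X\subset\P^N_K$ is geometrically connected of degree $V$ and that $L=\mathcal O(1)$ has the standard metric $\metr$.
We denote by $\PSH$ the set of continuous functions $\varphi$ on $\Xan$ for which $\metr\, q^{-\varphi}$ is semipositive, and by $\MA(\varphi)$ the associated measure.

We fix a non-empty compact open subset $M\subset X(K)$ and a smooth volume form $\sigma$ on $M$.
Let $d$ be the chordal distance.
For any $\beta>0$, the space $\Lambda^\beta$ consists of the functions $u\colon M\to\R$ with $|u(x)-u(y)|\le C\,d(x,y)^\beta$.
As $d$ is ultrametric, exponents $\beta>1$ make sense and play the role of higher differentiability.
Smooth, that is locally constant, functions lie in every $\Lambda^\beta$.
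We call $u$ \emph{positive} if it is the restriction of a function in $(1-\kappa)\PSH$ for some $\kappa\in(0,1)$.
This is the analogue of strictly positive curvature, and the zero function is an example.
The \emph{equilibrium measure} of $(M,u)$ is the Monge--Amp\`ere measure of the envelope
\[
P(u)\coloneqq\sup\{\psi\in\PSH\mid \psi\le u\text{ on }M\}.
\]

\begin{theo}\label{intro equilibrium}
Let $u\in\Lambda^{1+\alpha}$ with $0<\alpha\le1$.
\begin{enumerate}
\item We have $P(u)\in\PSH$ and $\MA(P(u))=f\sigma$ for a bounded function $f$ on $M$.
\item If $u$ is positive, then $f\in\Lambda^\alpha$ and $f>0$ everywhere.
\item For the split del Pezzo surface of degree six, $M=X(K)$ and $u=0$, the density $f$ does not lie in $\Lambda^\beta$ for any $\beta>1$.
\end{enumerate}
\end{theo}

Thus the operator $u\mapsto\MA(P(u))$ has order one.
As a consequence, the Fekete points of a $p$-adic manifold have a positive Lipschitz limit density, see Corollary \ref{Fekete}.
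The second result goes in the opposite direction.
For $A\ge1$, let $\mathscr V_A$ be the set of measures $f\sigma$ of mass $V$ such that $A^{-1}\le f\le A$ and $f$ is $A$-Lipschitz.
We put $\gamma\coloneqq2^{-n}(2n+1)^{-2}$.

\begin{theo}\label{intro regularity}
Let $\mu=f\sigma$ be a positive measure of mass $V$ with $f$ bounded.
\begin{enumerate}
\item There is $\varphi\in\PSH$, unique up to a constant, with $\MA(\varphi)=\mu$. It is H\"older continuous on $X(\Kb)$.
\item If $\mu\in\mathscr V_A$ and $\varphi|_M$ is positive, then $\varphi$ is Lipschitz on $X(\Kb)$ and $\varphi|_M\in\Lambda^{1+\gamma}$.
\item Let $u_0\in\Lambda^{1+\alpha}$ be positive, where $\alpha>0$, and let $A\ge 1$. Then $\varphi|_M$ is positive for all $\mu\in\mathscr V_A$ in a weak neighbourhood of $\MA(P(u_0))$.
\end{enumerate}
\end{theo}

In particular, on every $X$ the positive Lipschitz volume forms with a positive regular solution form a non-empty open set, and this set contains smooth volume forms.
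This falls short of a complete analogue of Yau's theorem.
We do not prove that the solution is positive for \emph{every} smooth volume form, which would correspond to Yau's second order estimate.

Theorem \ref{intro equilibrium} is shown in Section \ref{section equilibrium} and Theorem \ref{intro regularity} in Section \ref{section MA}.
In both proofs we compare a potential with its translates by small $K$-rational vectors.
The translates exist only near $M$, and positivity is what allows us to glue them to global functions.
The preparations adapt known methods.
Section \ref{section envelope} is an algebraic version of the Demailly regularization used in \cite{DDGHKZ}, and it takes the place of the test ideals in \cite{FGK}.
Section \ref{section discrete} combines the variational method of \cite{BFJ} with Ko{\l}odziej's estimates \cite{Kol}, for which we use an auxiliary equation as in \cite{GPT}.
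The stability argument is B{\l}ocki's \cite{Blo} and the mixed inequality \eqref{mixed} is obtained by approximation as in Dinew's work \cite{Din}.
Theorem \ref{intro regularity}(iii) is in the spirit of Savin's theorem on small perturbations \cite{Sav}.

\section{Semipositive metrics, balls and Monge--Amp\`ere measures}

We keep the notation of the introduction, with $n\ge1$.
All logarithms are taken to base $q$.
The letter $C$ stands for positive constants depending only on $X\subset\P^N_K$, on $M$ and on the bounds named in the statement at hand.

The set $\PSH$ is convex and contains $0$.
It is stable under maxima, addition of constants and uniform limits.
Its elements are the uniform limits of \emph{Fubini--Study functions} $\frac1m\max_i\log\|s_i\|$, where $s_i\in H^0(X,L^m)$ have no common zero \cite[\S7]{BE}.
Let $\theta$ be the curvature form of $\metr$ and $\theta_\varphi\coloneqq\theta+dd^c\varphi$.
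The mixed measures $\theta_{\varphi_1}\wedge\dots\wedge\theta_{\varphi_n}$ are positive of mass $V$, continuous under uniform convergence and compatible with base change.
If $\Theta$ is a product of $n-1$ forms $\theta_{\varphi_i}$, then
\[
[v,w]_\Theta\coloneqq-\int v\,dd^cw\wedge\Theta
\]
is symmetric and positive semidefinite on differences of elements of $\PSH$ \cite[\S2]{YZ}.
The energy $E$ is defined up to a constant by
$E(\psi)-E(\varphi)=\frac1{n+1}\sum_{j=0}^n\int(\psi-\varphi)\,\theta_\psi^j\wedge\theta_\varphi^{n-j}$.
It satisfies
\begin{equation}\label{energy}
\int(\psi-\varphi)\,\MA(\psi)\le E(\psi)-E(\varphi)\le\int(\psi-\varphi)\,\MA(\varphi).
\end{equation}

Let $U\subset\Xan$ be an open set on which $L$ has a frame of norm one.
We write $\SP(U)$ for the locally uniform limits of functions $\frac1m\max_i\log|f_i|$, where $f_i\in\mathcal O(U)$ have no common zero.
This convex cone contains the restrictions of all elements of $\PSH$.
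Chambert-Loir and Ducros define positive mixed measures $dd^cw_1\wedge\dots\wedge dd^cw_n$ for $w_i\in\SP(U)$.
These are multilinear, continuous under locally uniform convergence and invariant under analytic isomorphisms.
They agree with the measures above, and all these measures are local on $\Xan$.
See \cite[\S\S5.6, 6.9]{CLD} and \cite[\S8]{BE}.

A function on $\Xan$ which is locally of the form $\frac1m\max_i\log\|s_i\|$, for analytic sections $s_i$ without common zero, is a $\theta$-psh model function.
This holds because semipositivity of piecewise linear metrics is local and stable under minima \cite[\S\S2--3]{GM}.

\begin{lemma}\label{gluing}
Let $\psi\in\PSH$ and $w\in\SP(U)$. Assume that $\{w\ge\psi+\eta\}$ is a compact subset of $U$ for every $\eta>0$.
Then the function equal to $\max(\psi,w)$ on $U$ and to $\psi$ elsewhere lies in $\PSH$.
\end{lemma}

\begin{proof}
Let $Z\subset U$ be a compact neighbourhood of $\{w\ge\psi+\eta\}$.
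Approximate $\psi$ within $\eta$ by a Fubini--Study function $\psi'$, and $w-4\eta$ within $\eta$ on $Z$ by $w'=\frac1m\max_i\log|f_i|$.
Then $w'<\psi'$ on $\partial Z$.
The function equal to $\max(\psi',w')$ on $Z$ and to $\psi'$ elsewhere is thus a $\theta$-psh model function.
It converges uniformly to the given function as $\eta\to0$.
\end{proof}

\begin{lemma}\label{comparison}
\begin{enumerate}
\item If $w\le w'$ in $\SP(U)$, then $(dd^cw)^n\le(dd^cw')^n$ on $\{w=w'\}$.
\item For $\varphi,\psi\in\PSH$, we have $\MA(\psi)(\{\psi>\varphi\})\le\MA(\varphi)(\{\psi>\varphi\})$.
\end{enumerate}
\end{lemma}

\begin{proof}
By locality, the measure of $\max(w+\eta,w')$ agrees with $(dd^cw)^n$ on $\{w=w'\}$ for $\eta>0$. Letting $\eta\to0$ gives (i).
Locality for $\max(\psi-\eta,\varphi)$ shows $\MA(\psi)(\{\psi>\varphi+\eta\})+\MA(\varphi)(\{\psi<\varphi+\eta\})\le V$, which gives (ii).
\end{proof}

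The image of $X(\Kb)$ is dense in $\Xan$.
For $z\in X(\Kb)$, let $B(z,\delta)$ be the closed ball of radius $\delta$ in $X$ with respect to $d$.
For a bounded function $\psi$ on $X(\Kb)$, we set
\[
\psi^\delta(z)\coloneqq\sup\{\psi(z')\mid z'\in X(\Kb),\ d(z,z')\le\delta\}.
\]
By smoothness and compactness of $\Xan$, the largest Jacobian minor of the equations of $X$ is bounded away from zero.
Hence Hensel's lemma gives $\delta_0\in(0,1)$ such that every ball $B(z,\delta)$ with $\delta\le\delta_0$ is mapped isomorphically and isometrically onto a polydisc by $n$ of the affine coordinates.
For $\psi\in\PSH$, the number $\psi^\delta(z)$ is the value of $\psi$ at the Gauss point of this polydisc. It is a convex increasing function of $\log\delta$.

\begin{lemma}\label{capacity}
Let $A,\varepsilon>0$ and $\delta\in q^\Z$ with $\delta<\delta_0$. There is $c>0$ with the following property.
If $\varphi,\psi\in\PSH$ satisfy $|\psi|\le A$ and $\psi^\delta(z)\ge\varphi^\delta(z)+\varepsilon$ for some $z\in X(\Kb)$, then $\MA(\varphi)(\{\psi>\varphi+\varepsilon/2\})\ge c$.
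\end{lemma}

\begin{proof}
After a finite base change, $z$ is rational.
The function $\rho\coloneqq\log\max(d(\cdot,z),\delta)-A$ lies in $\PSH$, satisfies $\rho\le\psi$, and has mass one at the Gauss point $\xi$ of $B(z,\delta)$.
Choose $t\in(0,1)$ with $t(2A-\log\delta)<\varepsilon/2$ and put $\psi'\coloneqq(1-t)\psi+t\rho\le\psi$.
Then $\xi\in\{\psi'>\varphi+\varepsilon/2\}$, and Lemma \ref{comparison}(ii) gives the claim with $c=t^n$.
\end{proof}

\begin{lemma}[Maximum principle]\label{maximum}
Let $\varphi,\psi\in\PSH$ and assume that $\MA(\varphi)$ is carried by a compact set $F$.
Let $S\subset F$ be a Borel set, possibly empty, on which $\MA(\psi)\ge2\MA(\varphi)$.
If $\psi\le\varphi$ on $F\setminus S$, then $\psi\le\varphi$ on $\Xan$.
\end{lemma}

\begin{proof}
For $U\coloneqq\{\psi>\varphi\}$, Lemma \ref{comparison}(ii) yields $2\MA(\varphi)(U)\le\MA(\varphi)(U)$, so $\MA(\varphi)(U)=0$.
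If $U$ were non-empty, we would have $\psi^\delta(z)>\varphi^\delta(z)$ for some $z\in X(\Kb)$ and small $\delta$, contradicting Lemma \ref{capacity}.
\end{proof}

\section{Regularization and continuity of envelopes}\label{section envelope}

The function $\psi^\delta$ need not be $\theta$-psh. We show that this can be repaired by changing the radius by a bounded factor.

\begin{lemma}\label{derivatives}
There are $b\in\N_{>0}$ and $c_0\in(0,1]$ with the following property.
For $s\in H^0(X,L^m)$ and $j\ge0$, there are finite sets $D^j(s)\subset H^0(X,L^{m+bj})$ such that, for all $\delta<1$, we have on $X(\Kb)$
\[
\|s\|^{c_0\delta}\le\sup_{j\ge0}\ \max_{s'\in D^j(s)}\delta^j\|s'\|\le\|s\|^{\delta}.
\]
Here the superscripts on the outer terms denote suprema over balls.
\end{lemma}

\begin{proof}
Let $\widehat X\subset\mathbb A^{N+1}$ be the cone over $X$, defined by homogeneous equations over $\kcirc$.
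Let $g$ be a minor of size $N-n$ of their Jacobian matrix which does not vanish identically on $X$.
We call the $n+1$ coordinates not involved in the choice of $g$ free.
Let $z\in\widehat X(\Kb)$ be a vector of norm one with $g(z)\ne0$.
By Hensel's lemma, there is an analytic map $\Phi_z$ from the open unit polydisc of dimension $n+1$ to $\widehat X$ such that the free coordinates of $\Phi_z(w)-z$ are $g(z)^2w$ and $|\Phi_z(w)-z|\le|w|$.

View $s$ as a homogeneous function on $\widehat X\setminus\{0\}$.
The coefficient of $w^\alpha$ in $s\circ\Phi_z$ is the value at $z$ of $g^{2|\alpha|}\partial^{[\alpha]}s$, where $\partial^{[\alpha]}$ is the Hasse derivative in the free coordinates.
This rational function is homogeneous of degree $m+(2\deg g-1)|\alpha|$.
By the Cauchy estimates, its absolute value at $z$ times $\delta^{|\alpha|}$ is at most the supremum of $\|s\|$ on $B(z,\delta)$.
In particular it is bounded on vectors of norm one, so it is a regular section on the normal variety $X$.

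Choose $b$ larger than all the numbers $2\deg g$.
Let $D^j(s)$ consist of these sections, for all $g$ and all $|\alpha|=j$, multiplied by all monomials which bring the degree to $m+bj$.
The second inequality follows, at zeros of $g$ by continuity.
There is $c\in(0,1]$ such that for every $z$ some minor has $|g(z)|\ge c$.
By the uniqueness in Hensel's lemma, every point of $\widehat X$ within distance $c^2\delta$ of $z$ is then $\Phi_z(w)$ for some $|w|\le\delta$.
This gives the first inequality with $c_0=c^2$.
\end{proof}

\begin{lemma}\label{regularization}
For $A>0$, there is $c>0$ with the following property.
For every Fubini--Study function $\psi$ with $|\psi|\le A$ and every $\delta<1$, there is $\widetilde\psi\in\PSH$ with $\psi^{c\delta}\le\widetilde\psi\le\psi^\delta$ on $X(\Kb)$.
\end{lemma}

\begin{proof}
Write $\psi=\frac1m\max_i\log\|s_i\|$. For $s'\in D^j(s_i)$, put $\lambda\coloneqq bj/m$ and
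\[
p\coloneqq\frac1m\log(\delta^j\|s'\|),\qquad \widehat p\coloneqq\max\Bigl(\frac{p-\lambda A}{1+\lambda},-A\Bigr).
\]
Since $s'$ has degree $m(1+\lambda)$, we have $\widehat p\in\PSH$.
From $p\le\psi^\delta$ and $|\psi^\delta|\le A$, we get $\widehat p\le\psi^\delta$ and $p-2\lambda A\le\widehat p$.
Let $\widetilde\psi$ be the maximum of the finitely many $\widehat p$ with $\lambda\le1$.
For $\lambda>1$, we have $p-2\lambda A\le-A\le\widetilde\psi$.
With $c\coloneqq c_0q^{-2bA}$, Lemma \ref{derivatives} shows $\psi^{c\delta}\le\sup_{s'}(p-2\lambda A)\le\widetilde\psi$.
\end{proof}

\begin{prop}\label{envelope}
Let $\varphi\colon X(\Kb)\to[-A,A]$ be the supremum of a family in $\PSH$.
\begin{enumerate}
\item Let $\delta<1$. Assume that every $\psi\in\PSH$ with $|\psi|\le A+1$ and $\psi\le\varphi^\delta$ satisfies $\psi\le\varphi+\eta$. Then $\varphi^{c\delta}\le\varphi+\eta$, where $c>0$ depends only on $A$.
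\item If $\varphi$ is uniformly continuous for $d$, then it is the restriction of a function in $\PSH$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathscr T$ be the set of Fubini--Study functions $\psi$ with $-A-1\le\psi\le\varphi$.
It is stable under maxima and has supremum $\varphi$.
For $\psi\in\mathscr T$, Lemma \ref{regularization} gives $\psi^{c\delta}\le\widetilde\psi\le\varphi^\delta$. This proves (i).

For (ii), fix $\varepsilon>0$ and choose $\delta$ with $\varphi^\delta\le\varphi+\varepsilon$, $c\delta\in q^\Z$ and $c\delta<\delta_0$.
Suppose that $\psi\le\psi'$ in $\mathscr T$ and that $\psi'(z)>\psi^{c\delta}(z)+\varepsilon$ for some $z$.
By Lemma \ref{capacity}, the difference $E(\psi')-E(\psi)\ge\frac1{n+1}\int(\psi'-\psi)\MA(\psi)$ is bounded below by a positive number independent of $\psi$, $\psi'$ and $z$.
As $E$ is bounded on $\mathscr T$, this cannot happen if $E(\psi)$ is close enough to $\sup_{\mathscr T}E$.
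For such $\psi$, we get $\varphi-\varepsilon\le\psi^{c\delta}\le\widetilde\psi\le\varphi+\varepsilon$.
Hence $\varphi$ is a uniform limit of elements of $\PSH$.
\end{proof}

\section{Psh functions attached to the rational points}

Choose $r_0\in q^\Z$ with $qr_0<\delta_0$ such that $M$ is a union of balls of radius $r_0$ in $X(K)$. Put $r_k\coloneqq q^{-k}r_0$.
A \emph{$k$-ball} is a closed ball $B\subset\Xan$ of radius $r_k$ centred in $M$.
We write $\xi_B$ for its Gauss point and $F_k$ for the finite set of these points.
The measures
\[
\sigma_k\coloneqq q^{-kn}\sum_{\xi\in F_k}\delta_\xi
\]
converge weakly to a smooth volume form on $M$. Our results do not depend on the choice of $\sigma$, so we take $\sigma$ to be this limit.

Let $D$ be the union of the open balls of radius $qr_0$ centred in $M$.
After rescaling the affine coordinates, each component of $D$ is the polydisc $|T|\coloneqq\max_i|T_i|<q$, and it meets $M$ in $(\kcirc)^n$.
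A \emph{$k$-translation} is an automorphism $\tau$ of $D$ given on every component by $T\mapsto T+v$ for a fixed $v\in(\pi^k\kcirc)^n$.
It preserves $\sigma$ and every $k$-ball, and it moves points by at most $r_k$.

\begin{lemma}\label{reference}
There are $a>0$ and non-negative functions $H_k\in\PSH$, for $k\ge0$, with the following properties.
\begin{enumerate}
\item Let $\varrho$ be the distance from $T$ to $(\kcirc)^n$. On $D$, we have
\[
H_k=a\sum_{j=0}^kq^{-j}\min\bigl(1,\max(0,j+\log\varrho)\bigr),\qquad (dd^cH_k)^n=a^n\sigma_k .
\]
\item Outside $D$, we have $H_0\ge a$ and $H_k-H_{k-1}=aq^{-k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x$ run through centres of the balls of radius $r_0$ in $\P^N(K)$, and let $1/a$ be their number.
The function $a\sum_x\log\max(d(\cdot,x),r_0)$ is constant on $\P^N(K)$ by homogeneity. Subtract this constant and call the result $H'$.
By the ultrametric inequality, $H'=a\log^+(d(\cdot,x)/r_0)$ on the open ball of radius $qr_0$ around $x$, and $H'\ge a$ outside these balls.

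Let $\wp_k$ be the $k$-th iterate of the polynomial $(T^q-T)/\pi$.
It maps each of the $q^k$ discs of radius $q^{-k}$ centred in $\kcirc$ isomorphically onto the unit disc.
By induction on $k$, the function
\[
G_k\coloneqq q^{-k}\log\max\bigl(1,|\wp_k(T_1)|,\dots,|\wp_k(T_n)|\bigr)
\]
equals the sum in (i) without the factor $a$.
It is $q^{-k}$ times a pull-back of $\log^+|T|$, so $(dd^cG_k)^n=\sigma_k$.
For $|T|>1$, we have $G_k=\log|T|+e_k$ with $e_k\coloneqq\sum_{j=1}^kq^{-j}$.
Hence $aG_k$ on $D$ and $H'+ae_k$ elsewhere define a $\theta$-psh model function.
On those open balls of radius $qr_0$ around the points $x$ which do not meet $M$, we replace it by the constant $a+ae_k$ using Lemma \ref{gluing}.
This gives $H_k$.
\end{proof}

The uniform limit $H\coloneqq\lim_kH_k$ lies in $\PSH$ and vanishes on $M$. We have
\begin{equation}\label{H}
0\le H\le C\,d(\cdot,M),\qquad (dd^cH)^n=a^n\sigma\ \text{ on }D,
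\end{equation}
and $\{H\le a/2\}$ is a compact subset of $D$.

\begin{lemma}\label{integrability}
Let $\psi\in\PSH$ with $\sup\psi=0$. For $0\le j\le k$, we have
\[
0\le\int\psi\,(\sigma_j-\sigma_k)\le Cq^{-j}\qquad\text{and}\qquad\int|\psi|^{2n}\sigma_k\le C .
\]
In particular, every function in $\PSH$ which is non-positive on $M$ is at most $C$.
\end{lemma}

\begin{proof}
For $x\in M$ and $k\ge1$, let $d_k(x)\coloneqq\psi^{r_{k-1}}(x)-\psi^{r_k}(x)\ge0$.
By locality, $\MA(H_{k-1})-\MA(H_k)=a^n(\sigma_{k-1}-\sigma_k)$.
Integration by parts yields
\[
\int d_k\,\sigma=\int\psi\,(\sigma_{k-1}-\sigma_k)\le C\sup|H_k-H_{k-1}|\le Cq^{-k}.
\]
This proves the first claim.

Next we show $\psi(\xi_B)\ge-C$ for every $0$-ball $B$.
The supremum of $\psi$ is attained at one of the finitely many points $y$ lying over generic points of the special fibre of the closure of $X$ in $\P^N_\kcirc$.
Over a complete algebraically closed field which makes $y$ rational, $y$ and the centre of $B$ lie on an irreducible curve.
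On its normalization, fix a point of type 2 mapping into $B$.
The maximum of a $\theta$-psh function on this curve exceeds its value at that point by a bounded amount \cite{Thu}. This gives the bound.

By convexity in the logarithm of the radius, $d_k(x)\le\psi^{qr_0}(x)-\psi^{r_0}(x)\le C$.
Therefore $d_k$ has norm at most $Cq^{-k/2n}$ in $L^{2n}(\sigma)$, and summing over $k$ gives the second claim.
The last claim follows for $k\to\infty$.
\end{proof}

For $u\colon M\to\R$, let $\osc_k(u)$ be the largest oscillation of $u$ on a $k$-ball, and put
\[
\|u\|_*\coloneqq\sup|u|+\sum_{k\ge0}q^k\osc_k(u).
\]
This is finite if $u\in\Lambda^\beta$ for some $\beta>1$.

\begin{prop}\label{extension}
Assume $\|u\|_*<\infty$.
\begin{enumerate}
\item The function $u$ has an extension $\widetilde u\in C\|u\|_*\PSH$ with $|\widetilde u|\le C\|u\|_*$ and $|\widetilde u(z)-u(x)|\le C\|u\|_*\,d(z,x)$ for all $x\in M$ and $z\in X(\Kb)$.
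\item Let $w$ be this extension for $-u$. If $\psi\in\PSH$ and $\psi\le u$ on $M$, then $\psi+w\le C(1+\|u\|_*)H$. In particular, $\psi^\delta\le u+C(1+\|u\|_*)\delta$ on $M$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $S$ be a union of $k$-balls.
On the concentric open balls of radius $qr_k$, we replace $H_k$ by the constant $aq^{-k}$.
By Lemma \ref{gluing}, this gives $H_{k,S}\in\PSH$ with restriction $aq^{-k}1_S$ to $M$.
This function is constant on $k$-balls and lies between $0$ and $H+aq^{-k}$.
Hence $|H_{k,S}(z)-H_{k,S}(x)|\le C\,d(z,x)$ by \eqref{H}.

Let $u_k$ be the function whose value on each $k$-ball is the minimum of $u$ there, and let $u_{-1}\coloneqq\min u$.
Then $u_k-u_{k-1}$ is constant on $k$-balls with values in $[0,o_k]$, where $o_0=2\sup|u|$ and $o_k=\osc_{k-1}(u)$ for $k\ge 1$.
So it is $o_k$ times a convex combination of functions $1_S$.
In $u=u_{-1}+\sum_k(u_k-u_{k-1})$, we replace each $1_S$ by $a^{-1}q^kH_{k,S}$. This gives $\widetilde u$.

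(ii) The function $\psi'\coloneqq(\psi+w)/(1+C\|u\|_*)$ lies in $\PSH$ and is non-positive on $M$.
By Lemma \ref{integrability}, we have $\varepsilon\psi'\le a$ for a fixed $\varepsilon\in(0,1)$.
Thus $\varepsilon\psi'\le H$ on $M\cup(\Xan\setminus D)$, which carries $\MA(H)$.
The maximum principle gives $\varepsilon\psi'\le H$ everywhere.
\end{proof}

We call $\varphi\in\PSH$ \emph{extremal} if every $\psi\in\PSH$ with $\psi\le\varphi$ on $M$ satisfies $\psi\le\varphi$ on $\Xan$.
By the maximum principle, this holds if $\MA(\varphi)$ is carried by $M$.
We write
\[
\omega_k(\varphi)\coloneqq\sup_{X(\Kb)}(\varphi^{r_k}-\varphi).
\]
For every $k$-translation $\tau$, we have $|\varphi\circ\tau-\varphi|\le\omega_k(\varphi)$ on $D$.

\begin{coro}\label{modulus}
Let $\varphi$ be extremal with $|\varphi|\le A$. If $|\varphi-u|\le e$ on $M$, then
\[
\omega_k(\varphi)\le C\bigl((1+\|u\|_*)q^{-k}+e\bigr).
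\]
If $\varphi|_M\in\Lambda^\beta$ with $\beta\ne1$, then $\omega_k(\varphi)=O(q^{-k\min(\beta,1)})$.
\end{coro}

\begin{proof}
If $\psi\in\PSH$ and $\psi\le\varphi^\delta$, then Proposition \ref{extension}(ii) gives $\psi\le\varphi+2e+C(1+\|u\|_*)\delta$ on $M$, hence on $\Xan$.
Proposition \ref{envelope}(i) proves the first claim for $r_k<c$, and it is trivial otherwise.
For $\beta>1$, we take $u=\varphi|_M$.
For $\beta<1$, we take for $u$ the minimum of $\varphi|_M$ on $k$-balls, so that $e=O(q^{-k\beta})$ and $\|u\|_*=O(q^{k(1-\beta)})$.
\end{proof}

\section{The discrete Monge--Amp\`ere equation}\label{section discrete}

We solve the equation for measures on $F_k$ and prove estimates which are uniform in $k$.
For $t=(t_\xi)\in\R^{F_k}$, let
\[
P_t\coloneqq\sup\{\psi\in\PSH\mid\psi(\xi)\le t_\xi\text{ for all }\xi\in F_k\}.
\]
This function is bounded by Lemma \ref{integrability}.
The condition $\psi(\xi_B)\le t_{\xi_B}$ means that $\psi\le t_{\xi_B}$ on the whole ball $B$.
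Hence Proposition \ref{envelope}(i) applies with $\delta=r_k$ and $\eta=0$.
By Proposition \ref{envelope}(ii), $P_t$ agrees on $X(\Kb)$ with a function in $\PSH$.
By density, this function is the largest member of the family, and so $P_t\in\PSH$.
Clearly $|P_t-P_{t'}|\le\max_\xi|t_\xi-t'_\xi|$.

\begin{prop}\label{discrete}
\begin{enumerate}
\item The measure $\MA(P_t)$ is carried by $\{\xi\in F_k\mid P_t(\xi)=t_\xi\}$.
\item Every positive measure of mass $V$ on $F_k$ is of the form $\MA(P_t)$.
\item Let $\varphi=P_t$ and $h=P_{t'}$, let $\tau$ be a $0$-translation and let $s,s'\ge0$. For $\xi\in F_k$, we have
\[
\bigl(dd^c(s\,\varphi\circ\tau+s'h)\bigr)^n(\{\xi\})^{1/n}\ge s\,\MA(\varphi)(\{\tau\xi\})^{1/n}+s'\,\MA(h)(\{\xi\})^{1/n}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
(i) By continuity, we may assume that $t$ is rational. We consider only $m$ with $mt$ integral.
Let $R_m$ be the lattice of $s\in H^0(X,L^m)$ with $\|s(\xi)\|\le q^{mt_\xi}$ for all $\xi\in F_k$.
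A basis of $R_m$ defines a Fubini--Study function $\psi_m\le P_t$.
Since $P_t$ is a uniform limit of Fubini--Study functions from below, $\psi_m\to P_t$ uniformly as $m$ becomes sufficiently divisible.

Identify the $k$-ball with Gauss point $\xi$ with the unit polydisc and use a frame of norm one.
The reductions of the sections $\pi^{mt_\xi}s$ for $s\in R_m$ form a space $W_\xi$ of polynomials in $n$ variables over the residue field.
The map $R_m/\pi R_m\to\bigoplus_\xi W_\xi$ is injective, so
\[
\sum_\xi\dim W_\xi\ge Vm^n/n!-O(m^{n-1}).
\]
As $\psi_m$ is uniformly bounded above, the Cauchy estimates on the ball of radius $qr_k$ show that the elements of $W_\xi$ have degree $O(m)$.
Let $\Gamma_\xi\subset\N^n$ be the set of their leading exponents for a monomial order.
Then $\dim W_\xi=\#\Gamma_\xi\le\vol(\operatorname{conv}\Gamma_\xi)+O(m^{n-1})$.

Suppose $W_\xi\neq0$. Then $\psi_m(\xi)=P_t(\xi)=t_\xi$.
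On a suitable normal model, $R_m$ generates a model $\mathscr L$ of $L^m$ and $\xi$ corresponds to a component $Y$ of the special fibre.
The line bundle $\mathscr L|_Y$ is generated by $W_\xi$.
Counting leading exponents in the powers of $W_\xi$ gives $\deg_{\mathscr L}(Y)\ge n!\vol(\operatorname{conv}\Gamma_\xi)$, see \cite{KK}.
Since $\MA(\psi_m)(\{\xi\})\ge m^{-n}\deg_{\mathscr L}(Y)$, the finite set in (i) has mass at least $V-O(1/m)$ for $\MA(\psi_m)$.
The mass of a closed set is upper semicontinuous under weak convergence.
This proves (i), and it also shows
\begin{equation}\label{masses}
\MA(\psi_m)(\{\xi\})\longrightarrow\MA(P_t)(\{\xi\})\qquad(\xi\in F_k).
\end{equation}

(ii) By (i), the masses $m_\xi(t)\coloneqq\MA(P_t)(\{\xi\})$ are continuous in $t$. By (i) and \eqref{energy},
\[
\sum_\xi(t'_\xi-t_\xi)\,m_\xi(t')\le E(P_{t'})-E(P_t)\le\sum_\xi(t'_\xi-t_\xi)\,m_\xi(t).
\]
So $t\mapsto E(P_t)$ is differentiable with gradient $(m_\xi(t))_\xi$.
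Given masses $\mu_\xi\ge0$ of sum $V$, the function $E(P_t)-\sum\mu_\xi t_\xi$ is invariant under adding a constant to $t$.
It does not decrease if we replace $t$ by $P_t|_{F_k}$, whose oscillation is bounded in terms of $k$ by Lemma \ref{integrability}.
Hence it has a maximum, and there $m_\xi(t)=\mu_\xi$.

(iii) By continuity of the masses, \eqref{masses} and upper semicontinuity of the left side, we may replace $\varphi$ and $h$ by Fubini--Study functions.
For small rational $\varepsilon>0$, glue $\varepsilon\,\varphi\circ\tau+a/2$ on $D$ to the function $H'$ from the proof of Lemma \ref{reference} by taking the maximum.
This shows that $\varepsilon\,\varphi\circ\tau$ agrees near $\xi$ with a $\theta$-psh model function.
The claim is now the Khovanskii--Teissier inequality for two nef classes on the component of a model which corresponds to $\xi$.
\end{proof}

We put $\gamma_0\coloneqq1/(2n+1)$, so that $\gamma=2^{-n}\gamma_0^2$.

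\begin{prop}\label{estimates}
Let $\varphi\in\PSH$ with $\sup\varphi=0$ and $\MA(\varphi)\le A\sigma_k$. The following hold with constants independent of $k$.
\begin{enumerate}
\item Let $\psi\in\PSH$ with $|\psi|\le A$ and put $I\coloneqq\int\max(\psi-\varphi,0)\,\sigma_k$. Then $\sup(\psi-\varphi)\le C(I+I^{\gamma_0})$.
\item We have $|\varphi|\le C$ and $\omega_j(\varphi)\le Cq^{-j\gamma_0}$ for all $j$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $\mu\coloneqq\MA(\varphi)$, $S_s\coloneqq\{\psi>\varphi+s\}\cap F_k$ and $\nu(s)\coloneqq\mu(S_s)$.
Suppose $0<\nu(s)\le V/2$.
Proposition \ref{discrete}(ii) gives $h\in\PSH$ with $\sup h=0$ and $\MA(h)=V\nu(s)^{-1}1_{S_s}\mu$.
For $\varepsilon\coloneqq(2\nu(s)/V)^{1/n}$, the function $\psi'\coloneqq(1-\varepsilon)\psi+\varepsilon(h-A)$ satisfies $\psi'\le\psi$, and $\MA(\psi')\ge2\mu$ on $S_s$.
The maximum principle gives $\psi'\le\varphi+s$, hence $\psi-\varphi\le s+\varepsilon(2A-h)$.
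By Chebyshev's inequality and Lemma \ref{integrability},
\[
\nu(s+r)\le C(\varepsilon/r)^{2n}\le C\,\nu(s)^2r^{-2n}\qquad(r>0).
\]
So $\nu$ is at least halved when $s$ increases by $C\nu(s)^{1/2n}$.
Summing a geometric series, we find $\nu(s+C\nu(s)^{1/2n})=0$.
By the maximum principle, $\psi-\varphi\le s+C\nu(s)^{1/2n}$. This holds as well if $\nu(s)=0$.
Since $\nu(s)\le AI/s$, the choice $s=I^{\gamma_0}+2AI/V$ proves (i).

(ii) The first bound follows from (i) for $\psi=0$ and Lemma \ref{integrability}.
Let $\psi\in\PSH$ with $|\psi|\le C$ and $\psi\le\varphi^{r_j}$.
If $j\ge k$, then $I=0$. If $j<k$, then $I\le\int\varphi\,(\sigma_j-\sigma_k)\le Cq^{-j}$.
So $\psi\le\varphi+Cq^{-j\gamma_0}$ by (i), and Proposition \ref{envelope}(i) gives the second bound.
\end{proof}

\begin{prop}\label{stability}
Let $\varphi,\varphi'\in\PSH$ have supremum zero, with $\MA(\varphi)\le A\sigma_l$ and $\MA(\varphi')\le A\sigma_{l'}$. For $k\le\min(l,l')$, we have
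\begin{equation}\label{stability estimate}
|\varphi-\varphi'|\le C\Delta^\gamma,\qquad \Delta\coloneqq q^{-k}+\sum_{k\text{-balls }B}\bigl|\MA(\varphi)(B)-\MA(\varphi')(B)\bigr| .
\end{equation}
\end{prop}

\begin{proof}
By Proposition \ref{estimates}(ii), the function $w\coloneqq\varphi-\varphi'$ is bounded and varies by at most $Cq^{-k\gamma_0}$ on every $k$-ball. Therefore
\[
\sum_{i=0}^{n-1}[w,w]_{\theta_\varphi^i\wedge\theta_{\varphi'}^{n-1-i}}=\int w\,\bigl(\MA(\varphi')-\MA(\varphi)\bigr)\le C\Delta^{\gamma_0}.
\]
Choose $c\in\R$ and $g\colon F_k\to[-1,1]$ with $\int g\,\sigma_k=0$ and $g\cdot(w-c)=|w-c|$ on $F_k$. This is possible if $c$ is a median of $w$.
Let $\rho_\pm\in\PSH$ have supremum zero and measures $V\sigma(M)^{-1}(1\pm g)\sigma_k$. They are uniformly bounded by Proposition \ref{estimates}(ii).

Let $b_j$ be the maximum of $[w,w]_\Theta$ over the products $\Theta$ in which at most $j$ factors are $\theta_{\rho_\pm}$ and the others are $\theta_\varphi$ or $\theta_{\varphi'}$.
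We have $b_0\le C\Delta^{\gamma_0}$. For $\rho=\rho_\pm$, the identity
\[
[w,w]_{\theta_\rho\wedge\Theta'}=[w,w]_{\theta_\varphi\wedge\Theta'}+[w,\rho-\varphi]_{\theta_\varphi\wedge\Theta'}-[w,\rho-\varphi]_{\theta_{\varphi'}\wedge\Theta'}
\]
and the Cauchy--Schwarz inequality give $b_{j+1}\le b_j+Cb_j^{1/2}$.
One more application of Cauchy--Schwarz yields
\[
\frac{2V}{\sigma(M)}\int|w-c|\,\sigma_k=\int w\,\bigl(\MA(\rho_+)-\MA(\rho_-)\bigr)\le Cb_{n-1}^{1/2}\le C\Delta^{\gamma_0/2^n}.
\]
The same bound holds for $\sigma_l$ and $\sigma_{l'}$, by the estimate for $w$ on $k$-balls.
Proposition \ref{estimates}(i), used in both directions, gives $|w-c|\le C\Delta^\gamma$.
As $\varphi$ and $\varphi'$ have the same supremum, $|c|\le C\Delta^\gamma$.
\end{proof}

\section{The equilibrium measure}\label{section equilibrium}

In this section, we fix $u\in\Lambda^{1+\alpha}$ with $0<\alpha\le1$, and the constants may depend on $u$.

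\begin{proof}[Proof of Theorem \ref{intro equilibrium}(i)]
Define $t(k)\in\R^{F_k}$ by the minima of $u$ on the $k$-balls.
By Proposition \ref{extension}(ii), we have $P_{t(k)}\le P(u)\le P_{t(k)}+Cq^{-k}$.
Hence $\varphi\coloneqq P(u)$ lies in $\PSH$, and it is extremal.
By Proposition \ref{discrete}(i), the measure $\MA(\varphi)$ is carried by $M$.
Together with Proposition \ref{extension}(i), the same result gives $\int(\widetilde u-P_{t(k)})\,\MA(P_{t(k)})\to0$.
So $\MA(\varphi)$ is carried by the contact set $Z\coloneqq\{x\in M\mid\varphi(x)=u(x)\}$.

Let $w$ be the extension of $-u$. Then $\varphi+w\le CH$, with equality on $Z$.
Lemma \ref{comparison}(i) and \eqref{H} show that on $Z$ we have
\[
\MA(\varphi)\le\bigl(dd^c(\varphi+w)\bigr)^n\le C^n(dd^cH)^n=(Ca)^n\sigma.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro equilibrium}(ii)]
Let $\psi\in(1-\kappa)\PSH$ extend $u$.
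Then $\psi+\kappa H\in\PSH$ extends $u$ as well. Hence
\begin{equation}\label{gap}
\psi+\kappa H\le\varphi,
\end{equation}
with equality on $M$. By Lemma \ref{comparison}(i), we get $f\ge(\kappa a)^n$ almost everywhere.

Let $\tau$ be a $k$-translation and $v\coloneqq u-u\circ\tau$.
We have $\sup|v|\le Cq^{-k(1+\alpha)}$ and $\osc_j(v)\le2\min(\sup|v|,\osc_j(u))$. Thus $\|v\|_*\le Cq^{-k\alpha}$.
With the extension $\widetilde v$ from Proposition \ref{extension}(i) and $\varepsilon\in(0,1)$, consider
\[
W\coloneqq(1-\varepsilon)(\varphi\circ\tau+\widetilde v)+\varepsilon\psi\in\SP(D).
\]
We have $W=u$ on $M$.
Corollary \ref{modulus} gives $\omega_k(\varphi)\le Cq^{-k}$. Using $\alpha\le1$ and \eqref{gap}, we obtain
\[
W-\varphi\le Cq^{-k\alpha}-\varepsilon\kappa H .
\]
For large $k$, we can choose $\varepsilon=C'q^{-k\alpha}<1$ such that the right side is negative outside the compact set $\{H\le a/2\}$.
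By Lemma \ref{gluing}, $\max(\varphi,W)$ extends to a function in $\PSH$ which equals $u$ on $M$.
Therefore $W\le\varphi$ on $D$, with equality on $M$.
Lemma \ref{comparison}(i) now gives
\[
f\ge(1-\varepsilon)^nf\circ\tau\quad\text{almost everywhere}.
\]
The same holds for $\tau^{-1}$, so $|f\circ\tau-f|\le Cq^{-k\alpha}$ almost everywhere.
Averaging over all $k$-translations, we see that $f$ differs almost everywhere by at most $Cq^{-k\alpha}$ from its average $f_k$ over $k$-balls.
So the $f_k$ converge uniformly to a representative of $f$ in $\Lambda^\alpha$.
\end{proof}

The following example proves Theorem \ref{intro equilibrium}(iii).

\begin{exam}
Let $G$ be the envelope $P(0)$ for $\P^1(K)\subset\P^1$.
It vanishes on $\P^1(K)$. By symmetry, its measure is the $\mathrm{GL}_2(\kcirc)$-invariant probability measure $\nu$.

Let $X\subset(\P^1)^3$ be the closure of the surface $T_3=T_1T_2$, with the Segre embedding.
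This is the split del Pezzo surface of degree six.
The three projections $p_{ij}\colon X\to\P^1\times\P^1$ are isomorphisms outside finitely many points of the target.
For $\varphi\coloneqq\sum_ip_i^*G\in\PSH$, the projection formula gives $\MA(\varphi)=2\sum_{i<j}\mu_{ij}$, where $\mu_{ij}$ is the unique positive measure with push-forward $\nu\times\nu$ under $p_{ij}$.
So $\MA(\varphi)$ is carried by $X(K)$.
As $\varphi$ vanishes there, we have $\varphi=P(0)$.

On $\kcirc$, the measure $\nu$ is a Haar measure.
In the chart $(T_1,T_2)\in(\kcirc)^2$, the equilibrium measure is therefore a constant multiple of
\[
|dT_1\wedge dT_2|+|dT_1\wedge dT_3|+|dT_2\wedge dT_3|=(1+|T_1|+|T_2|)\,|dT_1\wedge dT_2|.
\]
This density is Lipschitz, and it does not lie in $\Lambda^\beta$ for any $\beta>1$.
\end{exam}

Let $s_1,\dots,s_{N_m}$ be a basis of $H^0(X,L^m)$.
A \emph{Fekete configuration} of degree $m$ is a point $(x_j)\in M^{N_m}$ which maximizes $\|\det(s_i(x_j))\|\,q^{-m\sum_j u(x_j)}$.

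\begin{coro}\label{Fekete}
As $m\to\infty$, Fekete configurations equidistribute to the measure $V^{-1}f\sigma$ of Theorem \ref{intro equilibrium}.
For $u=0$, the limit has a positive Lipschitz density.
\end{coro}

\begin{proof}
Since $M$ is Zariski dense, the maximum is non-zero. Choose the basis with $s_i(x_j)=0$ for $i\ne j$.
Then $\|s_i\|q^{-mu}$ attains its maximum over $M$ at $x_i$.
By definition of $\varphi=P(u)$, the function $\|s_i\|q^{-m\varphi}$ attains its maximum over $\Xan$ at $x_i$.
By the ultrametric inequality, $(x_j)$ maximizes the determinant for the metric $\metr\,q^{-\varphi}$ on all of $(X^{N_m})^{\mathrm{an}}$.
Relative volumes are differentiable at every continuous semipositive metric \cite{BGM}.
By \cite[\S10]{BE}, this implies that such maximizers equidistribute to $V^{-1}\MA(\varphi)$.
\end{proof}

\section{The Monge--Amp\`ere equation}\label{section MA}

\begin{proof}[Proof of Theorem \ref{intro regularity}(i)]
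By Proposition \ref{discrete}(ii), there is $\varphi_k\in\PSH$ of the form $P_t$ with supremum zero and $\MA(\varphi_k)=\sum_B\mu(B)\delta_{\xi_B}$, where $B$ runs through the $k$-balls.
By Proposition \ref{stability}, the $\varphi_k$ converge uniformly to some $\varphi\in\PSH$, and $\MA(\varphi)=\mu$.
Proposition \ref{estimates}(ii) shows that $\varphi$ is H\"older continuous with exponent $\gamma_0$.
Uniqueness is proved in \cite{YZ}.
\end{proof}

We always normalize solutions by $\sup\varphi=0$.
Proposition \ref{estimates}(ii) and the estimate \eqref{stability estimate} pass to the limit, so they hold for solutions with densities bounded by $A$.
Let $\varphi$ and $h$ be the solutions for bounded densities $f$ and $f'$.
The averages of $f$ and $f'$ over $k$-balls converge in $L^1(\sigma)$.
Hence Proposition \ref{discrete}(iii) gives in the limit
\begin{equation}\label{mixed}
\bigl(dd^c(s\,\varphi\circ\tau+s'h)\bigr)^n\ge\bigl(s\,(f\circ\tau)^{1/n}+s'(f')^{1/n}\bigr)^n\sigma
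\end{equation}
on $D$, for all $s,s'\ge0$ and all $0$-translations $\tau$.

The next result is the main estimate.
It says that a solution which is close to a positive function oscillates much less along $M$ than on $X(\Kb)$.

\begin{prop}\label{key}
Let $\varphi$ be the solution for $\mu=f\sigma\in\mathscr V_A$ and let $u\coloneqq\varphi|_M$.
Assume that some $\psi\in(1-\kappa)\PSH$ satisfies $u-e\le\psi\le u$ on $M$. Then
\[
\osc_k(u)\le C\bigl(\omega_k(\varphi)+q^{-k}\bigr)\bigl(q^{-k\gamma}+e\bigr)\qquad(k\ge k_0),
\]
where $C$ and $k_0$ depend only on $A$ and $\kappa$.
\end{prop}

\begin{proof}
We may assume $o\coloneqq\osc_k(u)>0$.
Choose a $k$-translation $\tau$ such that $v\coloneqq u\circ\tau-u$ takes the value $o$ at some point $x_0\in M$.
We have $|v|\le o$, and $v$ has mean zero on every $k$-ball.
Hence the set $S\coloneqq\{v>o/2\}$ satisfies $\sigma(S\cap B)\le\frac23\sigma(B)$ for every $k$-ball $B$.
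For large $k$, this gives $\mu(S\cap B)\le\frac34\mu(B)$.

We move mass into $S$.
Let $f'\coloneqq\frac43f$ on $S$ and $f'\coloneqq c_Bf$ on $B\setminus S$, where $c_B\in[0,1]$ is chosen such that $f'\sigma$ and $\mu$ have the same mass on $B$.
Let $h$ be the solution for $f'\sigma$. By \eqref{stability estimate}, we have
\[
|h-\varphi|\le Cq^{-k\gamma}.
\]
Put $\varepsilon\coloneqq4\omega_k(\varphi)/(\kappa a)+q^{-k}$ and $t\coloneqq C_1\varepsilon$, with a constant $C_1$ fixed below.
By Proposition \ref{estimates}(ii), we have $\varepsilon,t\le\frac12$ for large $k$. We consider
\[
\Psi\coloneqq(1-t)\bigl((1-\varepsilon)\,\varphi\circ\tau+\varepsilon\psi\bigr)+th\in\SP(D).
\]
As $f$ is Lipschitz and bounded below, $f\circ\tau\ge(1-C\varepsilon)f$.
By \eqref{mixed}, we get on $S$
\begin{equation}\label{strict}
(dd^c\Psi)^n\ge\Bigl(1-C\varepsilon+t\bigl((4/3)^{1/n}-1\bigr)\Bigr)^n\mu\ge(1+\varepsilon)\mu,
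\end{equation}
if $C_1$ is large enough in terms of $A$.

Next we locate the points where $\Psi-\varphi$ is large. We have
\[
\Psi-\varphi=(1-t)\bigl((1-\varepsilon)(\varphi\circ\tau-\varphi)-\varepsilon(\varphi-\psi)\bigr)+t(h-\varphi).
\]
Let $R\coloneqq\varepsilon e+t\sup|h-\varphi|$ and $\vartheta\coloneqq(1-t)(1-\varepsilon)\ge\frac14$.
On $M$, we get $|\Psi-\varphi-\vartheta v|\le R$.
Since $\varphi$ is extremal, $\varphi-\psi\ge\kappa H$.
By the choice of $\varepsilon$, it follows that $\Psi-\varphi\le R$ on $D\setminus\{H\le a/2\}$.

Suppose that $\vartheta o>4R$. Put $s\coloneqq\vartheta o/2+R$ and $U\coloneqq\{z\in D\mid\Psi(z)>\varphi(z)+s\}$.
Then $U$ is open, $x_0\in U$ and $U\cap M\subset S$. In particular $\mu(U)>0$.
By Lemma \ref{gluing}, $\max(\varphi,\Psi-s)$ extends to a function in $\PSH$ which exceeds $\varphi$ exactly on $U$.
Lemma \ref{comparison}(ii) gives $(dd^c\Psi)^n(U)\le\mu(U)$, which contradicts \eqref{strict}.
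We conclude that $o\le16R\le C\varepsilon(e+q^{-k\gamma})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro regularity}(ii)]
Proposition \ref{key} applies to $u=\varphi|_M$ with $e=0$.
Together with Corollary \ref{modulus}, it shows for $\beta\ne1$ that
\[
u\in\Lambda^\beta\ \Longrightarrow\ u\in\Lambda^{\min(\beta,1)+\gamma}.
\]
We start with a small $\beta>0$, chosen such that the exponent $1$ is never met.
After finitely many steps, we reach $u\in\Lambda^{1+\gamma}$.
Then Corollary \ref{modulus} gives $\omega_k(\varphi)=O(q^{-k})$, so $\varphi$ is Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro regularity}(iii)]
Let $\psi_0\in(1-2\kappa)\PSH$ extend $u_0$. Adding a constant, we assume $\sup P(u_0)=0$.
By Theorem \ref{intro equilibrium}(i), $P(u_0)$ is the solution for a bounded density, and it equals $u_0$ on $M$.
Fix $0<\beta<\min(\alpha,\gamma)$ and a large integer $k_1\ge k_0$. The constants below do not depend on $k_1$.
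Let $u\coloneqq\varphi|_M$ and $v\coloneqq u-u_0$.
By \eqref{stability estimate}, there is a weak neighbourhood of $\MA(P(u_0))$ such that
\[
|v|\le\tfrac12\,q^{-k_1(1+\beta)}
\]
for all $\mu\in\mathscr V_A$ in this neighbourhood. We prove by induction that
\begin{equation}\label{induction}
\osc_j(v)\le q^{-j(1+\beta)}\qquad(j\ge k_1).
\end{equation}

This is clear for $j=k_1$. Assume it for $k_1\le j\le k$.
Let $v_k$ be given by the minima of $v$ on the $k$-balls.
Then $\osc_j(v_k)\le\osc_j(v)$ for $j<k$ and $\osc_j(v_k)=0$ for $j\ge k$.
Hence $\|v_k\|_*\le Cq^{-k_1\beta}$.
For large $k_1$, Proposition \ref{extension}(i) extends $v_k$ to $\widetilde v_k\in\kappa\,\PSH$.
The function $\psi\coloneqq\psi_0+\widetilde v_k$ lies in $(1-\kappa)\PSH$ and satisfies $u-q^{-k}\le\psi\le u$ on $M$.
Corollary \ref{modulus}, applied with $u_0+v_k$, gives $\omega_{k+1}(\varphi)\le Cq^{-k}$.
Proposition \ref{key} with $e=q^{-k}$ then gives $\osc_{k+1}(u)\le Cq^{-k(1+\gamma)}$. Therefore
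\[
\osc_{k+1}(v)\le Cq^{-k(1+\min(\alpha,\gamma))}\le q^{-(k+1)(1+\beta)},
\]
provided that $k_1$ is large enough. This proves \eqref{induction}.

It follows that $\|v\|_*\le Cq^{-k_1\beta}$, so $v$ extends to $\widetilde v\in\kappa\,\PSH$.
Thus $u$ is the restriction of $\psi_0+\widetilde v\in(1-\kappa)\PSH$, and $u$ is positive.
\end{proof}

Finally, we justify the remark following Theorem \ref{intro regularity}.
If the solution $\varphi$ for a positive Lipschitz density is positive on $M$, then $\varphi=P(u_0)$ with $u_0=\varphi|_M\in\Lambda^{1+\gamma}$ by (ii). So (iii) gives openness in the Lipschitz norm.
For $u_0=0$, the equilibrium density is positive and Lipschitz by Theorem \ref{intro equilibrium}.
Its averages over $k$-balls define smooth volume forms in a fixed $\mathscr V_A$ which converge to the equilibrium measure.
For large $k$, their solutions are positive and lie in $\Lambda^{1+\gamma}$ on $M$.

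\end{document}
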